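\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\P{\mathbb P}\def\E{\mathbb E}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\En{\mathcal E}\def\F{\mathcal F}\def\e{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\TV}{TV}

\begin{document}
\title{Conformal loop ensembles: the percolation dimension of the carpet is
$1+(C+o(1))(\kappa-8/3)^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The percolation dimension of a set is the infimum of the Hausdorff dimensions of
the arcs it contains. We show that for the carpet of the conformal loop ensemble
it equals $1+(C+o(1))(\kappa-8/3)^2$ as $\kappa\downarrow 8/3$, with
$0<C<\infty$. More generally, for a planar Poisson soup of small intensity $q$
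that is invariant under similarities, the vacant set has percolation dimension
$1+(A+o(1))\rho^2q^2$. Here $\rho$ is an explicit second moment of the width of
the obstacles, and $A$ is a universal constant given by a Dirichlet problem among
random slits.
\end{abstract}

\section{Introduction}

For $\kappa\in(8/3,4]$, the conformal loop ensemble ${\rm CLE}_\kappa$ in a simply
connected domain is a conformally invariant random family of disjoint, non-nested
Jordan curves. Its \emph{carpet} $\Upsilon_\kappa$ consists of the points of the
open domain that no curve surrounds. Following Burdzy \cite{Bur}, let the
\emph{percolation dimension} $\Delta(F)$ of a set $F$ be the infimum of the
Hausdorff dimensions of the Jordan arcs in $F$. The value of
$\Delta(\Upsilon_\kappa)$ is not known for any $\kappa$. We determine its
asymptotics as $\kappa\downarrow8/3$.

The constant comes from the following problem. The \emph{slit process} is the
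Poisson process of vertical segments $\{x\}\times(y-h/2,y+h/2)$ with intensity
$2h^{-3}\,dx\,dy\,dh$. Write $\En(f)=\frac12\int f'^2$. Let $E(B,N)$ be the infimum
of $\En(f)$ over piecewise linear $f:[0,1]\to[-B,B]$ whose graph avoids all slits
with length in $(1/N,1]$. Define
\begin{equation}\label{eq:A}
A=\inf\Big\{a>0:\ \limsup_{N\to\infty}\P\big(E(B,N)\le a\log N\big)>0
\text{ for some }B<\infty\Big\}.
\end{equation}

\begin{theorem}\label{thm:cle}
We have $0<A<\infty$. If $0<a<A<b$ and $\kappa>8/3$ is close enough to $8/3$, then
almost surely
$$
1+a\Big(\frac{5\pi}{64}\Big)^2\Big(\kappa-\frac83\Big)^2\le\Delta(\Upsilon_\kappa)
\le1+b\Big(\frac{5\pi}{64}\Big)^2\Big(\kappa-\frac83\Big)^2 .
$$
\end{theorem}

We deduce this from a result on general soups. An \emph{obstacle} is a non-empty
bounded connected open set $U\subset\R^2$. Its \emph{anchor} $z(U)$ is the centre
of the smallest closed disc containing it, and its \emph{height} $h(U)$ is the
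length of its projection on the vertical axis. Let $\mu\ne0$ be a measure on
obstacles that is invariant under translations, rotations and dilations. Set
$$
\rho=\mu\big(z(U)\in[0,1]^2,\ h(U)>1\big),\qquad
\rho_*=\mu\big(z(U)\in[0,1]^2,\ \diam U>1\big),
$$
and assume $\rho_*<\infty$. Then $0<\rho\le\rho_*$. The \emph{soup} is a Poisson
process with intensity $q\mu$. Its \emph{vacant set} $V_q$ is the complement of the
union of its obstacles of diameter at most $1$. A \emph{continuum} is a compact
connected set with more than one point.

\begin{theorem}\label{thm:soup}
We have $0<A<\infty$. For every such $\mu$ and all $0<a<A<b$, the following hold
when $q$ is small enough.

(a) Almost surely, every continuum in $V_q$ has Hausdorff dimension at least
$1+a\rho^2q^2$.

(b) With probability at least $1/2$, there is a Jordan curve in $B(0,5)$ that
surrounds $B(0,1)$, avoids the closure of every obstacle of diameter at most $1$,
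and has upper box dimension at most $1+b\rho^2q^2$.
\end{theorem}

Let us derive Theorem~\ref{thm:cle}. By conformal invariance we may work in the
upper half-plane $\mathbb H$. The Brownian loop measure \cite{LW} chooses a root and
a duration according to $(2\pi t^2)^{-1}dz\,dt$, and then a Brownian bridge. Take a
Poisson process of loops with $q$ times this intensity, where
$$
q=\frac{(3\kappa-8)(6-\kappa)}{4\kappa}
=\Big(\frac{15}{16}+o(1)\Big)\Big(\kappa-\frac83\Big).
$$
Among the loops contained in $\mathbb H$, the outer boundaries of the outermost
clusters form a ${\rm CLE}_\kappa$ (\cite{SW}; see \cite{Lup} for the
normalization). The outer boundary of a single loop is a Jordan curve \cite{Wer},
and we take its inside as an obstacle. The diameter of a Brownian bridge has a
finite second moment, so $\rho_*<\infty$. The range $R$ of a standard
one-dimensional bridge has $\E R^2=\pi^2/6$. Hence
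$$
\rho=\int_0^\infty\P(\sqrt t R>1)\frac{dt}{2\pi t^2}=\frac{\pi}{12},\qquad
\rho q=\Big(\frac{5\pi}{64}+o(1)\Big)\Big(\kappa-\frac83\Big).
$$
An arc in $\Upsilon_\kappa$ is at positive distance from $\partial\mathbb H$, so it
avoids all obstacles of diameter at most $1/m$ for some integer $m$. Part (a) and
scaling give the lower bound.

The loops in $\mathbb H$ of diameter larger than $1$ that meet $B(0,5)$ have finite
mass. So with positive probability the curve $\Gamma$ of part (b) exists and avoids
all loops in $\mathbb H$. Each cluster then lies on one side of $\Gamma$. The other
side is open and connected and reaches the lower half-plane, so it lies outside the
outer boundary of that cluster. Thus no ${\rm CLE}_\kappa$ curve surrounds a point
of $\Gamma$, and $\Gamma\cap\mathbb H\subset\Upsilon_\kappa$. By ergodicity under
horizontal translations, such a curve almost surely exists somewhere along the real
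line. This gives the upper bound.

\begin{remark}
For discs with intensity $q\,r^{-3}dr\,dz$, where $r$ is the radius, we have
$\rho=2$ and $\Delta(V_q)=1+(4A+o(1))q^2$.
\end{remark}

\begin{remark}
We do not compute the value of $A$. The lower bound in Theorem~\ref{thm:cle} applies
to the geodesics of the carpet metric of \cite{Mil,MT}, but we do not prove that the
distance exponent of that metric equals $\Delta(\Upsilon_\kappa)$.
\end{remark}

\subsection{Related works}

Scale-invariant soups were studied by Broman and Camia \cite{BC}, and by Nacu and
Werner \cite{NW}, who found the first-order behaviour of the dimension of the whole
carpet at low intensity. That correction is linear in $q$. The curves of
${\rm CLE}_\kappa$ have dimension $1+\kappa/8$ \cite{Bef}, which bounds
$\Delta(\Upsilon_\kappa)$ from above, and the criterion of Aizenman and Burchard
\cite{AB} gives a lower bound larger than $1$. Miller \cite{Mil} and Miller and Tian
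\cite{MT} constructed the shortest-path metric on the carpet. For Mandelbrot
percolation, the grid analogue of a soup, crossings were constructed in \cite{CCD},
and their box dimension was bounded away from $1$ by Chayes \cite{Cha} and, with an
explicit bound, by Orzechowski \cite{Orz}. We know of no earlier result that
identifies even the order of $\Delta-1$ in any of these models. For the percolation
dimension of Brownian traces, see Shiraishi \cite{Shi}.

Several of our tools have earlier sources. The tree of sub-curves in
Section~\ref{sec:tree}, and the induction of Lemma~\ref{lem:badweight}, in which
averaging over children pays for a union bound, adapt the technique of Ding and
Zhang \cite{DZ} for Liouville first passage percolation, which builds on \cite{Orz}.
Lemma~\ref{lem:tree}(b) is an estimate of the type introduced by Jones \cite{Jon}.
The bad squares of Section~\ref{sec:upper} are a variant of those in \cite{CCD}.
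Gentle bending at every scale also appears in work of Ding and Goswami \cite{DG},
and a Dirichlet problem with a logarithmic optimal value, in a Brownian potential,
was studied by Otto, Palmieri and Wagner \cite{OPW}.

\subsection{Notation convention}

We write $B(z,r)$ for a closed disc, $|\gamma|$ for the length of a segment or
polygon, and $\TV$ for total variation. A \emph{polygon} is a piecewise linear curve
with finitely many pieces, called \emph{steps}. It may intersect itself. Two curves
are \emph{$r$-near} if they have parametrizations at uniform distance at most $r$.
All $\sigma$-fields are completed, and all choices are made measurably.

\subsection{Convention for constants and parameters}

Multiplying $q$ by a constant, we assume from now on that $\rho=1$. Constants $c,C$
may change from line to line and never depend on $q$. The intensity $q$ is always
chosen last. The symbols $O(\cdot)$ and $o(1)$ refer to $q\to0$ with all other
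parameters fixed.

\subsection{Outline of the proof}

Along a line, obstacles of size $r$ occur at spacing about $r/q$. Going tightly
around each one increases the length by a fraction of order $q$. Spreading each
detour over the whole spacing needs only slopes of order $q$, and costs a fraction
of order $q^2$. In a tube of length $\ell$ and width of order $q\ell$, the obstacles
look like slits and the extra length is about $q^2\ell\,\En(f)$.

This approximation holds for a bounded number of scales only. Over many scales a
curve turns through large angles, seeks out favourable regions, and meets rare
obstructions. For the lower bound, we split a curve into a tree of sub-curves and
show that reaching a favourable tube costs more length than it saves
(Sections~\ref{sec:tree} and~\ref{sec:lower}). For the upper bound, we refine a
polygon over long periods of scales (Section~\ref{sec:upper}). Definition
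\eqref{eq:A} supplies a good profile only with positive probability, so we try many
parallel tubes. A cruder procedure, which costs $Cq^2$ per scale, treats the small
part of the polygon that remains.

\section{Preliminaries on the slit process}\label{sec:slit}

\subsection{The slits of a soup}\label{sec:map}

Fix orthonormal coordinates and $\ell>0$. To an obstacle $U$ we associate the
vertical segment that has the abscissa of $z(U)$ and the same projection on the
vertical axis as $U$. We then divide abscissas by $\ell$ and ordinates by $q\ell$.
The resulting slit is marked with its \emph{size} $\diam U/(q\ell)$, which is at
least its length.

By translation invariance, $\mu$ is the product of Lebesgue measure and a measure on
shapes. By dilation invariance, obstacles of height larger than $tq\ell$ have
density $q(tq\ell)^{-2}$, and our map divides areas by $q\ell^2$. So the slits form
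exactly the slit process. In the same way, the joint law of the slits and of the
shapes measured in units of $q\ell$ does not depend on $q$, $\ell$ or the
coordinates. The centres of the slits of size larger than $t$ have intensity
$\rho_*t^{-2}$. Nothing changes if each slit is shifted vertically by a
deterministic function of its abscissa.

\subsection{Profiles with a margin}

\begin{lemma}\label{lem:lane}
Let $x_1<\dots<x_k$ be interior points of an interval $I$. Suppose that eight
distinct numbers in $[0,H]$, called lanes, are given, and that at most one lane is
forbidden at each $x_i$. Then there is a piecewise linear $\psi:I\to[0,H]$ that
equals a permitted lane at each $x_i$, is constant on the nearer third of both gaps
adjacent to $x_i$, and satisfies
$$
\int\psi'^2+H\TV(\psi')\le CH^2\sum_{i\le k-4}\frac1{x_{i+4}-x_i}.
$$
We may also make $\psi$ vanish near an end of $I$, if we add $CH^2/d$ to the bound,
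where $d$ is the distance from that end to the nearest $x_i$. The constant $C$ is
absolute.
\end{lemma}

\begin{proof}
Group the gaps $(x_i,x_{i+1})$ into consecutive blocks of four, and select the
longest gap of each complete block. The selected gaps separate the points into
groups of at most seven, so each group has a common permitted lane. Change lanes
linearly in the middle third of each selected gap. An end is treated in the same
way. If $k=0$, take $\psi=0$.
\end{proof}

The next lemma produces a profile that leaves room for later detours around smaller
obstacles.

\begin{lemma}\label{lem:profile}
Let $A<b<\infty$. There are $B\ge1$ and $\delta>0$ such that for every
$\Lambda\ge1$ there are arbitrarily small $u>0$ with the following property. With
probability at least $\delta$, some piecewise linear $f:[0,1]\to[-B,B]$ satisfies:

(i) $\En(f)\le b\log(1/u)$;

(ii) its graph is at vertical distance at least $\Lambda u$ from every slit with
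size in $(u,1]$;

(iii) the absolute values of the slopes of its pieces sum to at most
$4b\log(1/u)/(\Lambda u)$.
\end{lemma}

\begin{proof}
Choose $b_1>A$ and $\theta\in(1,2)$ with $\theta^4b_1<b$, and put
$\nu=(\theta-1)/2$. Enlarging every slit about its centre by the factor $\theta$
multiplies the intensity by $\theta^2$. So does stretching the plane vertically by
$\theta^2$, and this multiplies energies by $\theta^4$. Hence \eqref{eq:A} gives
$B_0$, $\delta>0$ and arbitrarily small $t$ for which the following holds with
probability at least $2\delta$. There is $g:[0,1]\to[-B_0,B_0]$ with
$\En(g)\le\theta^4b_1\log(1/t)$ whose graph is at vertical distance at least $\nu h$
from each slit of length $h\in(t,1]$.

Define $u$ by $2\Lambda u=\nu t/2$. Extend each slit with size in $(u,1]$ by
$2\Lambda u$ at both ends. Take the lanes $c_0t,\dots,c_7t$, where $c_0=0$, $c_1=3$
and $c_{i+1}=(4+2/\nu)c_i$ for $i\ge1$. Each extended slit meets at most one of the
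graphs $g+c_it$. Indeed, if $h\le t$, its extended length is at most $2t$. If $h>t$
and the slit is below $g$, it meets none. If $h>t$ and the slit is at distance
$y\ge\nu h$ above $g$, its extension lies at heights between $y/2$ and
$(3/2+1/\nu)y$ above $g$.

Let $x_1<\dots<x_k$ be the abscissas of the extended slits that meet the region
between $g$ and $g+c_7t$. The same bounds show that their centres are within
vertical distance $Ct$ of $g$. Lemma~\ref{lem:lane} gives $\psi$ such that $g+\psi$
avoids all the extended slits and
$$
\En(\psi)\le C_\nu\sum_i\frac{t^2}{x_{i+4}-x_i}.
$$
Fix a large $H$. By Cauchy--Schwarz, the indices for which $g$ oscillates by more
than $Ht$ on $[x_i,x_{i+4}]$ contribute at most $8\En(g)/H^2$ to the sum. For any
other index, either the term is at most $t$, or the five centres are within distance
$C_Ht$ of each other.

Consider the Poisson process of the centres of all slits of size larger than $u$.
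Give each square $Q$ of the grid $t\Z^2$ the weight
$$
\#\{\text{centres in }Q\}+\sum\frac{t}{\text{horizontal span}},
$$
where the sum is over sets of five centres within $\ell^\infty$-distance $C_Ht$ of
$Q$. These weights form a stationary field with finite range of dependence, and its
law does not depend on $t$. They have a finite third moment, because five uniform
points of $[0,1]$ have span less than $x$ with probability at most $5x^4$.

By \cite[Theorem~1]{CGGK}, for i.i.d.\ non-negative weights on $\Z^2$ with a finite
third moment, almost surely for all large $n$ every connected set of $n$ sites
containing the origin has weight at most $Cn$. This extends to our field by treating
each residue class of a sparse sublattice separately. The squares within distance
$Ct$ of the graph of $g$ lie in a connected set containing the origin with at most
$Ct^{-1}(1+\int|g'|)\le Ct^{-1}\sqrt{\log(1/t)}$ squares. So, outside an event whose
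probability tends to $0$ with $t$,
$$
\En(\psi)\le 8C_\nu H^{-2}\En(g)+C\sqrt{\log(1/t)} .
$$
Take $H$ large and then $t$ small. Since $\sqrt\En$ is a seminorm, $g+\psi$
satisfies (i). It is bounded by $B=B_0+1$, and it satisfies (ii) with $2\Lambda u$.

Finally, interpolate $g+\psi$ linearly at the successive points where it has moved
by $\Lambda u/2$, and keep it constant after the last such point. The resulting $f$
differs from $g+\psi$ by at most $\Lambda u$ and has no larger energy. Each
non-constant piece has energy $\Lambda u/4$ times its absolute slope, which gives
(iii).
\end{proof}

\section{Hierarchical structure of a curve}\label{sec:tree}

This section is deterministic. Set $K=100$, and let $s=1+\e\in[1,7/6]$.

\subsection{Construction of the tree}

A \emph{splitting} of a segment $v=[y,z]$ of length $\ell$ consists of $K$ segments
$v_i=[y_{i-1},z_i]$, its children, where $y_0=y$, $y_K=z$ and
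$$
|y_i-y|=\frac{i\ell}K,\qquad \frac\ell K\le|v_i|\le\frac{2\ell}K,\qquad
z_i=y_i\ \text{ unless }|v_i|=\frac{2\ell}K .
$$
Its \emph{excess} is $e(v)=\sum_i|v_i|-\ell\ge0$. If $e(v)<\ell/K$, the children
form a polygon from $y$ to $z$ of length $\ell+e(v)$. This polygon lies in an
ellipse with foci $y$ and $z$, and hence within distance $\sqrt{e(v)\ell}$ of $v$. A
\emph{tree} is obtained by repeated splitting, and a node is \emph{internal} if it
is split. We put
$$
w(v)=|v|^s,\qquad \xi(v)=\frac{e(v)}{q^2|v|},
$$
and call $w(v)$ the weight of $v$. Then
\begin{equation}\label{eq:growth}
K^{-\e}\big(1+q^2\xi(v)\big)w(v)\le\sum_iw(v_i)\le\big(1+q^2\xi(v)\big)w(v).
\end{equation}

A curve from $y$ to $z\ne y$ is \emph{admissible} if it stays in $B(y,2|z-y|)$. Its
\emph{chord} $v=[y,z]$ has a natural splitting. For $i<K$, let $y_i$ be the first
point of the curve at distance $i|v|/K$ from $y$, and let $y_K$ be its end. The
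$i$-th sub-curve runs from $y_{i-1}$ to $y_i$, but is stopped if it reaches distance
$2|v|/K$ from $y_{i-1}$. These sub-curves are admissible, and their chords are the
children of $v$. Iterating gives the \emph{full tree} of the curve. For a node $v$
with sub-curve $\gamma_v$, let $d(v)$ be the largest distance from a point of
$\gamma_v$ to $v$, and put $\beta(v)=d(v)/(q|v|)$.

\subsection{Weighted estimates}

Consider a polygon with steps $S_1,\dots,S_m$, and put $\Sigma=\sum_i|S_i|^s$. Take
the full tree of an admissible part of it, but do not split a node whose sub-curve
lies within a single step. Let $w_0$ be the weight of the root, and set
$$
W=\sum_{v\text{ internal}}w(v),\qquad X=\sum_{v\text{ internal}}w(v)\xi(v).
$$
Each generation has at most $m$ internal nodes, so all such sums converge. An
internal node $v$ is \emph{spoiled} if $\gamma_v$ uses a non-trivial part of a step
longer than $q^{3/2}|v|$.

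\begin{lemma}\label{lem:tree}
(a) $\Sigma\ge w_0+K^{-\e}q^2X-\e W\log K$.

(b) $\sum_vw(v)\beta(v)^2\le16KX$.

(c) The spoiled nodes have total weight $W_{\rm sp}\le4q^{-7/4}\Sigma$.

(d) If a set of internal nodes has total weight $W'$, then their descendants $j$
generations below have total weight at most $W'+jq^2X$.
\end{lemma}

\begin{proof}
The leaves are non-overlapping parts of steps, so their total weight is at most
$\Sigma$. Summing the first inequality in \eqref{eq:growth} over the internal nodes
gives (a). Iterating the second gives (d).

For (b), we have $d(v)\le2\sqrt{Ke(v)|v|}+\max_id(v_i)$. This follows from the
ellipse bound if $e(v)<|v|/K$, and from $d(v)\le2|v|$ otherwise. Squaring, and using
$(2/K)^{2-s}\le1/4$, we get
$$
w(v)\beta(v)^2\le8Kw(v)\xi(v)+\tfrac12\sum_iw(v_i)\beta(v_i)^2 .
$$
Now sum over the internal nodes, noting that $\beta=0$ on leaves.

For (c), a node spoiled by $S_i$ has an end of $S_i$ in the interior of its
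parameter interval. Such nodes lie on two nested sequences, along which lengths
decrease by a factor of at least $50$. Their total weight is at most
$4(q^{-3/2}|S_i|)^s$.
\end{proof}

\section{Multi-scale analysis for the lower bound}\label{sec:lower}

Fix $\eta\in(0,1/100]$. A segment $v$ is \emph{close} to a segment $\sigma$ if each
end of $v$ is within $\eta|\sigma|$ of the corresponding end of $\sigma$, and within
$q|\sigma|$ of the line through $\sigma$.

\subsection{The total weight of bad nodes}

Suppose that some segments are declared \emph{bad}, and that whether $[y,z]$ is bad
depends only on the obstacles contained in $B(y,3|z-y|)$. Consider the condition
\begin{equation}\label{eq:H}
\P(\text{some segment close to }\sigma\text{ is bad})\le\delta
\quad\text{for every }\sigma .
\end{equation}
Let $Y(\sigma)\ge0$ be the supremum, over finite trees whose root $v$ is close to
$\sigma$, of
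$$
\frac1{w(v)}\sum_{u\text{ internal}}w(u)\big(1_{\{u\text{ bad}\}}-\eta-\eta\xi(u)\big).
$$
It depends only on the obstacles contained in the disc of radius $4|\sigma|$ about
the start of $\sigma$.

\begin{lemma}\label{lem:badweight}
There is $\delta=\delta(\eta)>0$ such that, for $q\le1$, condition \eqref{eq:H}
implies $\E e^{Y(\sigma)}\le2$ for all $\sigma$.
\end{lemma}

\begin{proof}
Let $\ell=|\sigma|$. Consider the splittings of segments $v$ close to $\sigma$ with
$k\le\xi(v)<k+1$, where $k\ge0$ is an integer. The ends of the children lie in a
rectangle along $\sigma$ of length $C\ell$ and width $Cq\ell\sqrt{k+1}$. This is the
ellipse bound if $e(v)<|v|/K$, and otherwise it holds because $q^2(k+1)\ge1/K$.

Round these ends to a grid with mesh $c\ell/\sqrt{k+1}$ along $\sigma$ and $cq\ell$
across it. The sine of the angle between $\sigma$ and a rounded child is at most
$Cq\sqrt{k+1}$. So for $c=c(\eta)$ small, each child $v_i$ is close to its rounded
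version $\sigma_i$. The set $\mathcal T_k$ of tuples $(\sigma_1,\dots,\sigma_K)$ that
arise has at most $(C_\eta(k+1))^{2K}$ elements. For each tuple, $Y(\sigma_i)$
depends only on the obstacles in $B(y_{i-1},11|v|/K)$. These discs are disjoint when
the indices differ by at least $25$.

Let $Y_n$ be the supremum over trees of depth at most $n$. For a suitable
$\lambda\ge1$ we show by induction that $\E e^{\lambda Y_n(\sigma)}\le2$ for all
$\sigma$. We have $Y_0=0$. Since $w(v_i)\le w(v)/50$,
$$
Y_{n+1}(\sigma)\le\max(0,1_G+Z),\qquad
Z=\sup_{k\ge0}\ \max_{\mathcal T_k}\Big(-\eta(k+1)+\frac1{50}\sum_{i=1}^KY_n(\sigma_i)\Big),
$$
where $G$ is the event in \eqref{eq:H}. Each residue class of indices modulo $25$
gives four independent variables. H\"older's inequality over the $25$ classes yields
$\E\exp(\frac\lambda{25}\sum_iY_n(\sigma_i))\le2^4$. Therefore
$$
\E e^{2\lambda Z}\le16\sum_{k\ge0}(C_\eta(k+1))^{2K}e^{-2\lambda\eta(k+1)}\le\frac12
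$$
if $\lambda=\lambda(\eta)$ is large. With $\delta=e^{-2\lambda}$ we have
$\E e^{2\lambda1_G}\le2$, and Cauchy--Schwarz gives
$\E e^{\lambda Y_{n+1}(\sigma)}\le2$. Now let $n\to\infty$.
\end{proof}

\subsection{The probability of a bad segment}

Fix $a>0$, $B\ge1$ and an integer $J$, and set
$$
a'=\frac{a(1-6\eta)}{1+30\eta a},\qquad \e=a'q^2 .
$$
A segment of length $\ell$ is \emph{obstructed} if an obstacle of some diameter
$r\in[\frac12K^{\eta J}q\ell,\frac12\ell]$ has its anchor within distance $r$ of it.

Let $\gamma$ be an admissible curve with chord $v=[y,z]$. It is \emph{fine} if each
of its points is within $q^{3/2}|v|$ of a point that belongs to no obstacle contained
in $B(y,3|v|)$. It is \emph{regular} if
$$
\beta(v)\le B\qquad\text{and}\qquad
\sum_uw(u)\big(\xi(u)+\beta(u)^2\big)\le J^2w(v),
$$
where $u$ runs over the nodes of depth at most $6J$ in its full tree.

For a regular curve and small $q$, a node $u$ of depth $j\le6J$ has
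$w(u)\ge\frac12K^{-j}w(v)$. So $\xi(u)+\beta(u)^2\le2J^2K^j$, and $e(u)=O(q^2)|u|$.
It follows that the nodes of depth $j$ form a polygon from $y$ to $z$, that they make
angles $O(q)$ with $v$, and that
\begin{equation}\label{eq:reg}
|u|=(1+o(1))K^{-j}|v|,\qquad d(u)\le2JK^{-j/2}q|v| .
\end{equation}
In the polygon of depth $J$, replace each obstructed node by its descendants of depth
$6J$. We call the result the \emph{hybrid polygon}. A segment $v$ is \emph{cheap} if
it is the chord of a fine regular curve whose hybrid polygon has length at most
$(1+aq^2J\log K)|v|$. It is \emph{bad} if it is obstructed or cheap. This notion has
the locality required above.

\begin{lemma}\label{lem:badprob}
Fix $\eta$, $\delta$ and $B$.

(i) If $(1+9\eta)a<A$, then \eqref{eq:H} holds when $J$ is large and then $q$ is
small.

(ii) For the soup of discs, \eqref{eq:H} holds when $J$ is large, then $a$ is small,
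and then $q$ is small.
\end{lemma}

\begin{proof}
Take $\sigma=[0,\ell]\times\{0\}$. The probability that a segment close to $\sigma$
is obstructed is at most
$$
Cq\int_{K^{\eta J}q\ell/3}^{\ell}\ell r\,\frac{dr}{r^3}\le CK^{-\eta J}.
$$
It remains to consider cheap segments.

(i) Put $\ell'=(1-4\eta)\ell$, $N=K^{(1-\eta)J}$ and $\zeta=JK^{-3J}$. Apply
Section~\ref{sec:map} with $\ell'$, sending $[2\eta\ell,(1-2\eta)\ell]$ to $[0,1]$.
Consider the obstacles whose slits have length in $(1/N,1]$ and centre in
$[0,1]\times[-3B-1,3B+1]$. Their number, and their shapes in units of $q\ell'$, have
a law that does not depend on $q$. They are open and connected. So with probability
$1-o(1)$ each of them has diameter at most $q^{3/4}\ell$, and contains an arc that
comes within $\zeta q\ell'$ of its top and bottom heights and stays more than
$2q^{3/2}\ell$ from its boundary. We work on this event.

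Let $v$ be a cheap segment close to $\sigma$, with curve $\gamma$. After rescaling,
the hybrid polygon over $[0,1]$ is the graph of a function $f$ with $|f|\le3B$. Its
slopes before rescaling are $O(q)$, and $|v|$ exceeds its horizontal extent by at
most $3q^2\ell$. Hence
$$
(1-o(1))q^2\ell'\En(f)\le aq^2|v|J\log K+3q^2\ell .
$$
For large $J$ this gives $\En(f)\le(1+9\eta)a\log N$.

We claim that $f$ avoids all the slits under consideration once they are shortened by
$4\zeta$ at both ends. Suppose that $f$ meets such a shortened slit at abscissa $x$,
and let $U$ be its obstacle. Every point of the unscaled slit is within $\diam U$ of
the anchor, and $\diam U>q\ell'/N$. So any node of depth $J$ that meets this slit is
obstructed. Thus at $x$ the hybrid polygon agrees with the polygon of depth $6J$.

Across the vertical strip spanned by $U$, the rescaled height of the latter polygon
changes by $o(1)$. By \eqref{eq:reg}, all points of $\gamma$ in the strip have
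rescaled height within $3\zeta$ of $f(x)$. So $\gamma$ crosses a rectangle from left
to right, while the arc in $U$ crosses it from bottom to top. The two must meet,
which is impossible since $\gamma$ is fine. This proves the claim.

In our region, the intensity of the shortened slits differs from that of the original
ones by a measure of total mass at most $CB\zeta N^3=CBJK^{-3\eta J}$. So the
probability that some segment close to $\sigma$ is cheap is at most
$$
\P\big(E(3B,N)\le(1+9\eta)a\log N\big)+CBJK^{-3\eta J}+o(1).
$$
By \eqref{eq:A}, the first term tends to $0$ as $J\to\infty$.

(ii) Let $R$ be large. There are $CR^2$ lines such that, over the middle third of
$\sigma$, each segment close to $\sigma$ is within $q\ell/R$ of one of them. For each
line, count the discs with radius in $[3q\ell/R,4q\ell/R]$ whose centre lies over
that middle third and within $q\ell/R$ of the line. This count is Poisson with mean
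at least $cR$. Fix $R$ so that $CR^2e^{-cR}\le\delta/2$. Then, with probability at
least $1-\delta/2$, every segment $v$ close to $\sigma$ has an interior point $z$ for
which $B(z,q\ell/R)$ lies in the closure of such a disc.

If $v$ is cheap, the ellipse bound for the polygon of depth $J$ and \eqref{eq:reg}
give $\beta(v)\le\sqrt{aJ\log K}+2JK^{-J/2}$. This is less than $1/(2R)$ when $J$ is
large and then $a$ is small. The curve then crosses the perpendicular to $v$ at $z$
within $2q\ell/(3R)$ of $z$, so it is not fine.
\end{proof}

\subsection{Proof of the lower bound}

\begin{prop}\label{prop:lower}
Theorem~\ref{thm:soup}(a) holds for every finite $a\in(0,A)$. For the soup of discs,
it holds for some $a>0$, whatever the value of $A\in[0,\infty]$.
\end{prop}

\begin{proof}
Fix $\eta$. Take $\delta$ from Lemma~\ref{lem:badweight}, and $B$ with
$16K/B^2\le\eta/3$. Choose $a$ and $J$ as in either part of Lemma~\ref{lem:badprob},
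with $(6J+1)(16K+1)\le\eta J^2/3$. We show that every continuum in $V_q$ has
dimension at least $s=1+a'q^2$. This suffices, since $a'\to a$ as $\eta\to0$.

\medskip\noindent{\bf Step 1.} Consider a polygon with vertices in $V_q$, and the tree
of Lemma~\ref{lem:tree}. Assume that its root has length at most $1/10$ and is close
to some $\sigma$ with $Y(\sigma)\le1/q$. We prove that $\Sigma\ge w_0/3$.

The bad internal nodes have total weight $W_{\rm bad}\le\eta W+\eta X+w_0/q$. Call an
internal node \emph{active} if it is neither spoiled nor bad, its sub-curve is
regular, and none of its ancestors $J$, $2J$, $3J$ or $4J$ generations above is
obstructed. An unspoiled internal node has a fine sub-curve, and for small $q$ all
its descendants within $6J$ generations are internal. By Lemma~\ref{lem:tree}(b) and
Markov's inequality, the unspoiled internal nodes that are not regular have weight at
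most $2\eta X/3$. By Lemma~\ref{lem:tree}(d), the condition on ancestors excludes
weight at most $4W_{\rm bad}+10Jq^2X$. So the active nodes have total weight
\begin{equation}\label{eq:act}
W_{\rm act}\ge(1-5\eta)W-6\eta X-W_{\rm sp}-5w_0/q .
\end{equation}

For an active node $v$, let $I(v)$ be the set of nodes that are split in forming its
hybrid polygon. Since $v$ is not cheap, $\sum_{u\in I(v)}e(u)\ge aq^2|v|J\log K$.
Therefore
$$
\sum_{u\in I(v)}w(u)\xi(u)\ge K^{-6J\e}\,w(v)\,aJ\log K .
$$
Distinct active nodes $v,v'$ whose depths are congruent modulo $J$ have disjoint sets
$I(v),I(v')$. Otherwise one of them would be $iJ$ generations below an obstructed
node for some $0\le i\le4$. So each node belongs to at most $J$ of these sets, and
$X\ge K^{-6J\e}W_{\rm act}\,a\log K$. With \eqref{eq:act} and $\log K<5$, this gives
for small $q$
$$
K^{-\e}X\ge a'W\log K-C(W_{\rm sp}+w_0/q).
$$
Parts (a) and (c) of Lemma~\ref{lem:tree} now yield
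$\Sigma\ge w_0-Cq^{1/4}\Sigma-Cqw_0$. Hence $\Sigma\ge w_0/3$ for small $q$.

\medskip\noindent{\bf Step 2.} Fix a small $q$ and let $\ell=2^{-n}$. For a square of
the grid $\ell\Z^2$, each segment of length $\ell$ starting in it is close to one of
$Cq^{-4}$ fixed segments $\sigma$. Call the square \emph{unsafe} if $Y(\sigma)>1/q$
for one of them. By Lemma~\ref{lem:badweight}, this has probability at most
$Cq^{-4}e^{-1/q}$. These events have a bounded range of dependence. By the Peierls
argument and Borel--Cantelli, almost surely for all large $n$, no path of $n$
distinct unsafe squares, consecutive ones touching, meets $[-n,n]^2$.

Let $F\subset V_q$ be a continuum. For large $n$, it therefore has a point $y$ in a
square that is not unsafe, and a point $z$ with $|z-y|>\ell$. Take any finite open
cover of $F$. By connectedness, it contains a chain of distinct sets leading from $y$
to $z$ in which consecutive intersections meet $F$. This gives a polygon from $y$ to
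$z$ with vertices in $F$, for which $\Sigma$ is at most the sum of the $s$-th powers
of the diameters in the cover. Apply Step 1 to its part up to the first point at
distance $\ell$ from $y$. That sum is then at least $\ell^s/3$, so $F$ has Hausdorff
dimension at least $s$.
\end{proof}

\section{Multi-scale construction for the upper bound}\label{sec:upper}

\subsection{Good squares}

Let $M\ge10^6$ be an absolute integer constant, fixed in Lemma~\ref{lem:step}, and
put $r_i=M^{-i}$. A square of \emph{level} $i\ge0$ is a square of the grid $r_i\Z^2$.
It has $M^2$ children of level $i+1$. It is \emph{marked} if it contains the anchor
of an obstacle with diameter in $(r_{i+1},r_i]$.

Fix integers $k\ge1$ and $P>k+1$. Levels divisible by $P$ are \emph{special}, and the
others are \emph{ordinary}. The \emph{bad} squares form the smallest family with the
following properties.
\begin{itemize}
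\item Marked squares are bad.
\item A square of an ordinary level with at least two bad children is bad.
\item A square of a special level $j$ that contains a bad square of one of the levels
$j+1,\dots,j+k$ is bad.
\end{itemize}
The other squares are \emph{good}. A square is marked with probability at most
$\rho_*M^2q$. Ignore all levels beyond a given one, use upward induction, and then
remove the truncation. This shows that, for small $q$, a square is bad with
probability at most $2\rho_*M^2q$ at ordinary levels and at most $C_kq$ at special
levels. A square of an ordinary level has two bad children with probability $O(q^2)$.

Let $\F_i$ be generated by the obstacles with diameter in $(r_{i+1},1]$ and the
states, good or bad, of the squares of levels up to $i$. The \emph{content} of a
square of level $i$ is the set of obstacles of diameter at most $r_{i+1}$ anchored in
it. Given $\F_i$, the contents of different squares are independent. In a good square
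of an ordinary level, the content is Poisson conditioned on there being at most one
bad child. So for ordinary $i$, any $m$ distinct children of good squares satisfy
\begin{equation}\label{eq:pm}
\P(\text{all }m\text{ are bad}\mid\F_i)\le p^m,
\end{equation}
where $p=Cq\ge q$ if level $i+1$ is ordinary, and $p=C_kq$ if it is special.

A polygon is \emph{$i$-clear} if it is at distance at least $2r_i$ from all bad
squares of level $i$, and at least $r_i$ from all obstacles with diameter in
$(r_{i+1},1]$.

\subsection{Passing from one level to the next}

Let $T(\gamma)$ be the sum of the absolute turning angles of a polygon $\gamma$. Let
$\gamma$ be the graph of $g$ over $[x_0,x_1]$ with $|g'|\le1$, and let $\tilde\gamma$
be the graph of $g+\psi$. Taylor's formula and integration by parts give
\begin{equation}\label{eq:pert}
\begin{split}
|\tilde\gamma|&\le|\gamma|+\|\psi\|_\infty T(\gamma)+|\psi(x_0)|+|\psi(x_1)|+\En(\psi),\\
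T(\tilde\gamma)&\le2T(\gamma)+\TV(\psi').
\end{split}
\end{equation}
Each end of a polygon will be designated \emph{free} or \emph{guarded}, and we put
$$
\tau(\gamma)=T(\gamma)+2\,\#\{\text{free ends}\}.
$$

\begin{lemma}\label{lem:step}
Let $i$ be ordinary, $r=r_{i+1}$ and $D\ge r_i$. Condition on a $\sigma$-field
containing $\F_i$ that determines an $i$-clear polygon $\gamma$. Assume that the
squares of level $i+1$ within distance $r_i$ of $\gamma$ satisfy the bound
\eqref{eq:pm}, and that those of them within distance $D$ of a guarded end are good.
Then there is an $(i+1)$-clear polygon $\gamma'$, which is $Cr$-near $\gamma$ and is
determined by $\gamma$ and $\F_{i+1}$, such that
$$
\E\big[|\gamma'|+r\tau(\gamma')\big]\le(1+Cp^2)|\gamma|+r_i\tau(\gamma)+CG,
$$
where $G$ is $rp\big(1+\log^+\frac r{pD}\big)$ times the number of guarded ends. The
constant $C$ is absolute. The polygon is unchanged near a guarded end, and a free end
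moves by a rule that depends only on its position and $\F_{i+1}$.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $M$. Enlarge each bad child of a good
square to the concentric closed square of side $5r$. Whenever two rectangles meet,
replace them by their bounding rectangle. A rectangle formed from $m$ squares has
sides at most $5mr$, and a set of diameter less than $r_i$ meets at most four parent
squares. So no merger can produce $5\le m\le8$. We end with disjoint rectangles of
diameter at most $30r$. Any polygon that is $Cr$-near $\gamma$ and avoids their
interiors is $(i+1)$-clear, provided $M$ is large.

Cut $\gamma$ at no more than $10T(\gamma)$ vertices into arcs with $T\le1/10$. These
arcs have at most $C\tau(\gamma)$ unguarded ends in total. In suitable coordinates,
each arc is the graph of a function $g$ over an interval $I$, with $|g'|\le1/5$.

For one arc, consider the rectangles that meet the region between $g$ and $g+700r$.
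Assign to each the abscissa of the centre of one of its bad squares. Call it
\emph{crowded} if this abscissa is within $10^4r$ of another one or of an end of $I$.
There is no rectangle near a guarded end. So by \eqref{eq:pm}, the expected number of
crowded rectangles, summed over all arcs, is at most $C(p^2|\gamma|/r+\tau(\gamma))$.

Let $x_1<x_2<\cdots$ be the abscissas of the other rectangles. Each of them meets at
most one of the graphs $g,g+100r,\dots,g+700r$. Lemma~\ref{lem:lane} gives $\psi$,
vanishing near guarded ends, such that $g+\psi$ avoids them all. We use
$x_{j+4}-x_j\ge x_{j+2}-x_j$ and separate the terms with $x_{j+2}-x_j>r/p$. By
\eqref{eq:pm} with $m=1$ and $m=3$,
$$
\E\sum_j\frac{r^2}{x_{j+4}-x_j}
\le C|I|\frac pr\cdot rp+C|I|\Big(\frac pr\Big)^3\int_0^{r/p}\frac{r^2}t\,t\,dt
\le Cp^2|I|.
$$
In the same way, the term for a guarded end has mean at most
$Crp(1+\log^+\frac r{pD})$.

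Join each new graph to the ends of its old arc by vertical segments. If a free end of
$\gamma$ lies in a rectangle, extend the polygon by a segment to the lower left
corner of that rectangle. Call these graphs and segments \emph{parts}.

Now follow the polygon. When a part enters the interior of a rectangle, delete the
polygon from there until it next reaches the boundary after that part's last visit to
the interior. Insert a route along the boundary instead. The deleted portion has
diameter at most $Cr$, and the operation adds at most $Cr$ to the length and $C$ to
$T$. It occurs at most once for each arc and crowded rectangle, and at most four
times for each added segment.

Let $\gamma'$ be the result. By \eqref{eq:pert} and Lemma~\ref{lem:lane},
$$
\E\big[|\gamma'|+r\tau(\gamma')\big]\le|\gamma|+C\big(p^2|\gamma|+r\tau(\gamma)+G\big).
$$
Fix $M$ to be at least $100$ times all the constants above.
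\end{proof}

\subsection{Passing through one period}

\begin{prop}\label{prop:period}
Let $A<b<\infty$ and $\eta\in(0,1/100]$. There are $k$ and arbitrarily large $P$ such
that the following holds for small $q$. Put $L=P\log M$, let $j$ be special, and let
$e=j+P-1$. Let $\gamma$ be an $\F_j$-measurable $j$-clear polygon with free ends and
$T(\gamma)\le1/10$. Then there is an $\F_e$-measurable $e$-clear polygon $\gamma'$,
which is $(r_j/10)$-near $\gamma$, such that
$$
\E\big[|\gamma'|+r_e\tau(\gamma')\mid\F_j\big]
\le\big(1+(b+C\eta)q^2L\big)|\gamma|+\frac{r_j}{41}\tau(\gamma).
$$
Here $C$ depends only on $\mu$, and the ends move by the rule of
Lemma~\ref{lem:step}.
\end{prop}

\begin{proof}
Take $B$ and $\delta$ from Lemma~\ref{lem:profile}. Choose $n$, $k$ and $\Lambda$ so
that
$$
(1-\delta/2)^n\le\eta,\qquad \eta M^{k-1}\ge(6n+2)B,\qquad
\Lambda\ge6M+8Mb/\eta .
$$
Constants $C_\eta$ may depend on these choices, but not on $P$. Put
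$$
i_0=j+k,\qquad \ell=\frac{r_{i_0}}{\eta q},\qquad
u=\frac{r_{e+1}}{q\ell}=\eta M^{k-P},\qquad D=u^3\ell .
$$
A \emph{profile} is a piecewise linear $f:[0,1]\to[-B,B]$ with $\En(f)\le bL$, whose
absolute slopes sum to at most $4bL/(\Lambda u)$, and which is at vertical distance
at least $\Lambda u$ from all slits with size in $(u,1]$. Apply
Lemma~\ref{lem:profile} with $M\Lambda$, and round its $u$ upwards by a factor of at
most $M$. This shows that, for arbitrarily large $P$, a profile exists with
probability at least $\delta$.

Condition on $\F_{i_0}$. By the rule for special levels, every polygon that is
$(r_j/100)$-near $\gamma$ is $i_0$-clear.

\medskip\noindent{\bf Step 1.} We search for profiles. Cut $\gamma$ into pieces of
length $(1+3\eta)\ell$ and one shorter remainder. Call a piece \emph{flat} if it has
$T\le\sqrt q$. The other pieces and the remainder have total length at most
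$2\ell\tau(\gamma)/\sqrt q$. In coordinates along its chord, a flat piece is the
graph of a function $g$ with $|g'|\le2\sqrt q$, over an interval containing
$[-\eta\ell,\ell+\eta\ell]$ in its interior. Its \emph{tracks} are the sets
$$
\big\{(x,y):\ -D\le x\le\ell+D,\ \ |y-g(x)-6mBq\ell|\le(B+1)q\ell\big\},
\qquad m=1,\dots,n .
$$
They lie within $r_j/100$ of $\gamma$. The squares of level $i_0$ that meet a track
are \emph{tested}. Each track has $O(1/q)$ tested squares, all of them good. Since
$T(\gamma)\le1/10$, different tracks have disjoint sets of tested squares, even if
they belong to different pieces.

A track \emph{succeeds} if the contents of its tested squares satisfy the following
conditions.
\begin{itemize}
\item[(i)] Their slits, taken after subtracting $g+6mBq\ell$, admit a profile.
\item[(ii)] Every obstacle of diameter larger than $r_{e+1}$ among them has its anchor
at an abscissa in $[D,\ell-D]$.
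\item[(iii)] Every bad subsquare of level at most $e$ is marked.
\end{itemize}
These contents are Poisson conditioned on an event of probability $1-O(q)$. Under the
Poisson law, (i) has probability at least $\delta$, (ii) fails with probability at
most $CBu^{-2}D/\ell+o(1)=CBu+o(1)$, and (iii) fails with probability $O(q)$. So for
large $P$ and small $q$, the tracks succeed independently, each with probability at
least $\delta/2$.

On each flat piece with a successful track, choose one such track $m$ and a profile
$f$. Add to $g$ the function that equals $q\ell(6mB+f(x/\ell))$ on $[0,\ell]$,
vanishes outside $[-\eta\ell,\ell+\eta\ell]$, and is linear on the two remaining
intervals. Call the part over $[0,\ell]$ \emph{protected}. Let $\tilde\gamma$ be the
new polygon. By \eqref{eq:pert},
\begin{equation}\label{eq:len}
|\tilde\gamma|\le|\gamma|+\frac{r_j}{100}\tau(\gamma)+(bL+C_\eta)q^2|\gamma| .
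\end{equation}
Let $T_{\rm pr}$ be the sum of the absolute turning angles of $\tilde\gamma$ on the
protected arcs, including their ends. Since $r_e=Muq\ell$, the bound on the slopes of
a profile gives
\begin{equation}\label{eq:turn}
r_eT_{\rm pr}\le2r_e\tau(\gamma)+(\eta L+C_\eta)q^2|\gamma| .
\end{equation}
A protected arc has slope $o(1)$, and its margin is $\Lambda uq\ell\ge6r_e$. So it is
at distance at least $5r_e$ from all obstacles with diameter in $(r_{e+1},1]$. By
(iii), it is $e$-clear.

\medskip\noindent{\bf Step 2.} We treat the remaining arcs $\alpha$ of
$\tilde\gamma$. Declare their ends at protected arcs to be guarded. There are at most
$2|\gamma|/\ell$ such ends, and
\begin{equation}\label{eq:rest}
\E\sum_\alpha|\alpha|\le5\eta|\gamma|+\frac{2\ell\tau(\gamma)}{\sqrt q},\qquad
r_{i_0}\sum_\alpha\tau(\alpha)\le2r_{i_0}\tau(\gamma)+C_\eta q^2|\gamma| .
\end{equation}
Apply Lemma~\ref{lem:step} to each of these arcs for $i=i_0,\dots,e-1$, with $D/2$ in
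place of $D$. At level $i$ we condition on $\F_i$ and on the information that $\F_e$
contains about the tested squares.

Let us check the hypotheses. The arcs move by less than $r_{i_0}=\eta q\ell$ in
total. So they come within $r_i$ of tested squares only at the two ends of a chosen
track, at abscissas outside $[D/2,\ell-D/2]$. By (ii) and (iii), there are no bad
squares of levels $i_0,\dots,e$ there. In untested squares, \eqref{eq:pm} is not
affected by the extra conditioning. Finally, within distance $D$ of a guarded end,
the function added to $g$ changes by at most $C_\eta u^3q\ell\le q\ell/4$. So the
squares that the lemma requires to be good all lie in the chosen track.

Write $\Psi_i=\sum_\alpha(|\alpha|+r_i\tau(\alpha))$ for the arcs at level $i$. We
have $1+\log^+(2r_{i+1}/(pD))\le CL$ and $\sum_{i\ge i_0}r_{i+1}\le\eta q\ell$. So the
terms $G$ sum to at most $C\eta q^2L|\gamma|$, and
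\begin{equation}\label{eq:psi}
\E\Psi_e\le(1+Cq^2L)\big(\E\Psi_{i_0}+C\eta q^2L|\gamma|\big).
\end{equation}
Let $\gamma'$ consist of the final arcs and the protected arcs. Combining
\eqref{eq:len}--\eqref{eq:psi}, we get
$$
\E\big[|\gamma'|+r_e\tau(\gamma')\big]
\le|\gamma|+\big((b+C\eta)L+C_\eta\big)q^2|\gamma|
+\Big(\frac{r_j}{100}+6r_{i_0}+o(1)r_j\Big)\tau(\gamma).
$$
Taking $P$ so large that $C_\eta\le\eta L$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:soup}}

\begin{prop}\label{prop:upper}
Theorem~\ref{thm:soup}(b) holds for every finite $b>A$. It also holds for some finite
$b$, whatever the value of $A\in[0,\infty]$.
\end{prop}

\begin{proof}
Let $\Gamma_0$ be the boundary of $[-2,2]^2$, viewed as a polygon with two coinciding
free ends. It is $0$-clear with probability $1-O(q)$, and we work on this event.

Suppose that $j$ is special and that $\Gamma_j$ is $\F_j$-measurable and $j$-clear.
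Cut it into at most $10T(\Gamma_j)+1$ arcs with free ends and $T\le1/10$. Their
values of $\tau$ sum to at most $41\tau(\Gamma_j)$. Apply
Proposition~\ref{prop:period} to each arc separately. Ends that coincide move
together, so the results join up into a closed polygon. Each junction has a turning
angle of at most $\pi$, which the two free ends there already pay for in $\tau$. One
more application of Lemma~\ref{lem:step}, with $p=C_kq$, gives $\Gamma_{j+P}$.

Put $\Phi_j=|\Gamma_j|+r_j\tau(\Gamma_j)$. Since $k$ was chosen before $P$, for large
$P$ we obtain
$$
\E\Phi_{j+P}\le\big(1+(b+C\eta)q^2L\big)\E\Phi_j,\qquad\text{and so}\qquad
\E\Phi_j\le Cr_j^{-(b+C\eta)q^2}.
$$
With suitable parametrizations, the polygons converge uniformly to a closed curve
$\Gamma$ that is $(r_j/2)$-near $\Gamma_j$ for every special $j$. Thus $\Gamma$ is at
positive distance from each obstacle of diameter at most $1$. It is covered by
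$C(1+|\Gamma_j|/r_j)$ discs of radius $r_j$. By Markov's inequality and
Borel--Cantelli, its upper box dimension is almost surely at most $1+(b+C\eta)q^2$.

The curve $\Gamma$ lies in $B(0,5)\setminus B(0,1)$ and winds once around the origin.
Its image is a locally connected continuum that separates $0$ from $\infty$, so it
contains a Jordan curve that does the same. Since $b>A$ and $\eta$ were arbitrary,
the first assertion follows.

For the second, declare all levels ordinary and use Lemma~\ref{lem:step} alone. Then
$\E\Phi_{i+1}\le(1+Cq^2)\E\Phi_i$ for all $i$, and we conclude in the same way.
\end{proof}

It remains to show that $0<A<\infty$. Apply Propositions~\ref{prop:lower}
and~\ref{prop:upper} to the soup of discs. If $A=\infty$, the first assertion of
Proposition~\ref{prop:lower} contradicts the second assertion of
Proposition~\ref{prop:upper}. If $A=0$, the first assertion of
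Proposition~\ref{prop:upper} contradicts the second assertion of
Proposition~\ref{prop:lower}. This completes the proof of Theorem~\ref{thm:soup}.
\qed

\end{document}
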